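\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\m}{\mathfrak m}
\newcommand{\h}{\mathfrak h}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Stable fluctuations for the SHE in $d\ge3$]{Stable fluctuations and the critical point for the stochastic heat equation in $d\geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the smoothed multiplicative stochastic heat equation
$$\d u_{\eps,t}=\tfrac12\Delta u_{\eps,t}\,\d t+\beta\eps^{\frac{d-2}2}u_{\eps,t}\,\d B_{\eps,t},\qquad u_{\eps,0}=1,$$
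in dimension $d\ge3$. Let $\beta_2$ be its $L^2$ threshold and $\bar\beta$ the threshold between weak and strong disorder. We show that $\beta_2<\bar\beta$ and that weak disorder holds at $\bar\beta$. For every $\beta\le\bar\beta$, the pointwise limit of the solution has an exact power tail $cu^{-p(\beta)}$. For $\beta_2<\beta<\bar\beta$, the rescaled fluctuations converge to the heat equation driven by an additive $p(\beta)$-stable noise. At $\beta_2$ they are Gaussian, with a logarithmic correction.
\end{abstract}
\maketitle

\section{Motivation and introduction}

The stochastic heat equation (SHE) driven by a space-time white noise $\xi$,
$$\partial_tu=\tfrac12\Delta u+u\,\xi,$$
is ill posed in dimension $d\ge3$, as is the KPZ equation formally solved by $\log u$. One therefore smooths the noise in space at scale $\eps$, multiplies it by $\beta\eps^{(d-2)/2}$, and lets $\eps\to0$. The smoothed solution $u_\eps$ has the law of the partition function of a continuous directed polymer of length $\eps^{-2}$.

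Mukherjee, Shamov and Zeitouni \cite{MSZ} found a threshold $\bar\beta\in(0,\infty)$ for this model. Below it, $u_\eps(x)$ converges in law to a positive variable $Z_\infty$ (\emph{weak disorder}). Above it, $u_\eps(x)$ tends to zero (\emph{strong disorder}). For small $\beta$ they also proved that spatial averages of $u_\eps$ become deterministic. The case $\beta=\bar\beta$ and the law of $Z_\infty$ were left open.

Cosco, Nakajima and Nakashima \cite{CNN} extended this law of large numbers to the whole weak disorder phase, where $Z_\infty$ is now known to have a moment of order larger than one \cite{BLM}. The fluctuations around the law of large numbers are Gaussian (Edwards--Wilkinson) for small $\beta$ \cite{GRZ}, and in fact for all $\beta$ below the threshold $\beta_2$ for $L^2$-boundedness \cite{CNN}. The inequality $\beta_2<\bar\beta$ appears in \cite{CNN} as a widely held belief.

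More is known for the \emph{discrete directed polymer} \cite{CY}. There, the two thresholds differ \cite{BS1,BS2,BT}. Junk and Lacoin proved that weak disorder holds at the critical point \cite{JL1,JL3}, that $\P(Z_\infty>u)$ is within constant factors of $u^{-p}$ for some $p\ge1+2/d$ \cite{JL2}, and a local limit theorem in the whole phase \cite{JL4}. The fluctuations are Gaussian in the $L^2$ region \cite{LZ}. Beyond it, their size is $\eps^{d-(d+2)/p+o(1)}$ \cite{J1,JL2}, and a limit driven by L\'evy noise is expected, see \cite{JN}. To our knowledge, neither the exact order of these fluctuations nor their limit law has been obtained for $\beta\ge\beta_2$, on the lattice or in the continuum.

This article identifies both, for the smoothed SHE and every $\beta\in[\beta_2,\bar\beta)$. The limit is stable of index $p(\beta)$, and this index takes every value in $(1+2/d,2]$. The main step is the exact asymptotics $\P(Z_\infty>u)\sim cu^{-p}$, which we prove for all $\beta\le\bar\beta$. On the way we show that $\beta_2<\bar\beta$ and that $\bar\beta$ belongs to the weak disorder phase. We do not obtain a limit law for the fluctuations at $\bar\beta$ itself. There we show only that they vanish more slowly than every power of $\eps$.

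\section{Main results}
\subsection{Preliminaries}
Fix $d\ge3$. We write $\B(y,r)$ for Euclidean balls and $\B_r=\B(0,r)$. Let $\phi\ge0$ be smooth, even, supported in $\B_{r_0}$ and of integral one. Put $V=\phi\star\phi$ and $\phi_y=\phi(y-\cdot)$. Let $B$ be a cylindrical Wiener process on $L^2(\R^d)$, and let $B_{\eps,t}$ be its convolution in space with $\eps^{-d}\phi(\cdot/\eps)$. We consider the It\^o equation
$$\d u_{\eps,t}=\tfrac12\Delta u_{\eps,t}\,\d t+\beta\eps^{\frac{d-2}2}u_{\eps,t}\,\d B_{\eps,t},\qquad u_{\eps,0}=1,$$
and set $u_\eps=u_{\eps,1}$ and $u_\eps(f)=\int u_\eps f$ for $f$ in the Schwartz space $\mathcal S$. With $E_x$ the expectation for a Brownian motion $W$ started at $x$, define
$$\Lambda_t=\exp\Big\{\beta\int_0^t\!\!\int\phi_y(W_s)\,B(\d s,\d y)-\frac{\beta^2V(0)t}2\Big\},\qquad Z_t(x)=E_x[\Lambda_t],\qquad Z_t=Z_t(0).$$

We take the following from \cite{MSZ}. The fields $u_\eps(x)$ and $Z_{\eps^{-2}}(x/\eps)$ have the same law. The martingale $Z_t$ either is uniformly integrable with $Z_\infty>0$ a.s.\ (weak disorder), or tends to zero a.s. For some $\bar\beta\in(0,\infty)$, the first case occurs for $\beta<\bar\beta$ and the second for $\beta>\bar\beta$. Finally, let
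$$\beta_2=\sup\{\beta:\sup_t\E Z_t^2<\infty\},\qquad p=p(\beta)=\sup\{q\ge1:\ t^{-1}\log\E Z_t^q\to0\}.$$

\subsection{Main results: the critical point, the tail and the fluctuations}

\begin{theorem}[The weak disorder phase]\label{thm1}
We have $\beta_2<\bar\beta$, and weak disorder holds if and only if $\beta\le\bar\beta$. For these $\beta$, $u_\eps(x)$ converges in law to $Z_\infty>0$, and $u_\eps(f)\to\int f$ in $L^1(\P)$ for $f\in\mathcal S$. The function $p$ is finite and strictly decreasing on $(0,\bar\beta]$ and continuous on $[\beta_2,\bar\beta]$, with $p(\beta_2)=2$ and $p(\bar\beta)=1+2/d$.
\end{theorem}

This is the continuum counterpart of the lattice results of \cite{BS1,BS2,BT,JL1,JL3,J2}. It is proved in Section \ref{sec1}. As in \cite{JL1,JL2}, we use that a large partition function comes with a localized endpoint. Our proof of $\beta_2<\bar\beta$ does not go through pinning models. In $d=3$ it uses the Efimov effect.

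\begin{theorem}[The exact tail]\label{thm2}
For every $\beta\in(0,\bar\beta]$, the limit $\lim_{u\to\infty}u^{p(\beta)}\,\P(Z_\infty>u)$ exists and lies in $(0,\infty)$.
\end{theorem}

The proof is in Section \ref{sec2}. The statement is an infinite-dimensional analogue of Kesten's theorem on products of random matrices \cite{Kes}.

Let $Q_t=\e^{t\Delta/2}$. For $p\in(1,2]$, let $\mathcal L$ be the centered $p$-stable white noise on $[0,1]\times\R^d$ without negative jumps, normalized by $\E\e^{-\mathcal L(g)}=\exp\iint g^p$ for $g\ge0$. It is Gaussian when $p=2$. The solution of $\partial_t\mathcal U=\frac12\Delta\mathcal U+\dot{\mathcal L}$ started from zero is given at time one by
$$\mathcal U_p(f)=\int_0^1\!\!\int Q_{1-s}f(y)\,\mathcal L(\d s,\d y).$$

\begin{theorem}[Fluctuations beyond the $L^2$ region]\label{thm3}
Let $\beta\in[\beta_2,\bar\beta)$ and $p=p(\beta)$. Put
$$b_\eps=\eps^{\,d-\frac{d+2}p}\quad\text{if }\beta>\beta_2,\qquad b_\eps=\eps^{\frac{d-2}2}\sqrt{\log(1/\eps)}\quad\text{if }\beta=\beta_2.$$
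There is $\sigma=\sigma(\beta)\in(0,\infty)$ such that, jointly for finitely many $f\in\mathcal S$,
$$b_\eps^{-1}\Big(u_\eps(f)-\int f\Big)\longrightarrow\sigma\,\mathcal U_p(f)\qquad\text{in law as }\eps\to0.$$
\end{theorem}

Together with \cite{CNN}, this determines the fluctuations for every $\beta<\bar\beta$. The proof is in Section \ref{sec3}, along with that of the following corollary.

\begin{cor}\label{cor}
At $\beta=\bar\beta$, for every nonzero $f\in\mathcal S$, the quantity $\E|u_\eps(f)-\int f|$ tends to zero and is of order $\eps^{o(1)}$.
\end{cor}

\begin{remark}
The proof of Theorem \ref{thm3} needs $\int^\infty t^{-d(p-1)/2}\d t<\infty$, which fails at $\bar\beta$. The exact order and the limit law at that point remain open.
\end{remark}

\subsection{A measure-valued Feynman--Kac representation}\label{secFK}
Let $\rho$ be a finite measure on $\R^d$, of mass $|\rho|$. Nonnegative functions are identified with measures. Set
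$$\rho_t(g)=\int\rho(\d x)E_x[\Lambda_tg(W_t)],\qquad Z^\rho_t=|\rho_t|,\qquad\tau_u=\inf\{t:Z^\rho_t\ge u\}.$$
Then $(\rho_t)$ is a weakly continuous strong Markov process, linear in $\rho$, with mean $Q_t\rho$. Its concentration is measured by
$$\Psi_q(\rho)=\int(\phi\star\rho)^q\quad(q\ge1),\qquad\m(\rho)=\sup\phi\star\rho .$$
The continuous martingale $Z^\rho$ has bracket $\beta^2\int_0^t\Psi_2(\rho_s)\d s$.

The function $\Psi_q$ is convex and superadditive. It is comparable to $\sum_I\rho(I)^q$, the sum running over unit lattice cubes $I$. With $\gamma(q)=d(q-1)/2$, we have
\begin{equation}\label{psi}
c\,\m^q\le\Psi_q\le\m^{q-1}|\rho|,\qquad\Psi_q(Q_t\rho)\le\min\big(\Psi_q(\rho),C|\rho|^qt^{-\gamma(q)}\big).
\end{equation}
Constants $c,C>0$ may depend on $d,\phi,\beta$ and on exponents, but not on $\rho$ or on time. We write $\|\cdot\|_q$ for the norm of $L^q(\P)$. Three standard facts will be used.

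\smallskip
(F1) Conditioning on the noise in a space-time region switches it off elsewhere. Similarly, as in \cite{MSZ}, for $\theta<1$ the process at $\theta\beta$ is the conditional expectation given $B$ of the process at $\beta$ driven by $\theta B+\sqrt{1-\theta^2}B'$, with $B'$ an independent copy. Both operations decrease expectations of convex functionals. By time reversal, $f_t(g)$ and $g_t(f)$ have the same law for functions $f,g\ge0$.

\smallskip
(F2) Let $g\ge0$ be bounded and $X=\rho_t(g)$. Define $X_{s,y}\le CX$ by inserting the factor $\phi_y(W_s)$ in the definition of $X$. For $G(x)=x^q$ or $G(x)=\e^{-x}$, Kahane's interpolation formula \cite{Kah} gives
\begin{align}
\partial_{\beta^2}\E G(X)&=\frac12\int_0^t\!\!\int\E\big[G''(X)X_{s,y}^2\big]\,\d y\,\d s,\label{int1}\\
-\partial_s\E G\big((Q_s\rho)_{t-s}(g)\big)&=\frac{\beta^2}2\int\E\Big[G''\big((Q_s\rho)_{t-s}(g)\big)\,\big((\phi_yQ_s\rho)_{t-s}(g)\big)^2\Big]\d y.\label{int2}
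\end{align}
In \eqref{int2}, $s$ is the time up to which the noise is switched off.

\smallskip
(F3) Since $\phi\ge0$, the variables $Z_t^\rho$ are increasing functions of the noise. Increasing functions of a white noise are positively correlated (Harris' inequality, see \cite{Pitt}).

\section{Proof of Theorem \ref{thm1}: moments and stopping times}\label{sec1}

We begin with the growth of $A_t=A_t(q)=\E\Psi_q((\delta_0)_t)$.

\begin{lemma}\label{basic}
With constants that are locally uniform in $(q,\beta)$,
\begin{gather}
\E\Psi_q(\rho_t)\le\min\big(|\rho|^qA_t,\ \e^{Ct}\Psi_q(\rho)\big),\qquad cA_t\le\E Z_t^q\le C+C(1+t)^{d(q-1)}A_t,\label{up}\\
\E\Psi_q(\rho_{t+1})\ge cA_t\Psi_q(\rho)\qquad(t\ge1).\label{low}
\end{gather}
Moreover $p<\infty$, and $A_t(q)$ is bounded in $t$ if and only if $q\le p$. The function $p(\beta)$ is nonincreasing and left-continuous.
\end{lemma}
\begin{proof}
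The bound by $|\rho|^qA_t$ is convexity, and $cA_t\le\E Z_t^q$ is clear. Each path satisfies $\|\Lambda_t\|_q\le\e^{Ct}$, so Minkowski's inequality gives
$$\|\phi\star\rho_t(y)\|_q\le\e^{Ct}Q_t(\phi\star\rho)(y).$$
This yields the bound by $\e^{Ct}\Psi_q(\rho)$. For the last bound in \eqref{up}, write $Z_t=\int\phi\star(\delta_0)_t$. Use the display on $|y|>C'(1+t)$, and H\"older's inequality on the complement.

By superadditivity, it suffices to prove \eqref{low} for a probability measure $\nu$ on a unit cube at the origin. Then $Q_2\nu\ge cQ_1\delta_0$. Switching off the noise on $[0,2]$, we get
$$\E\Psi_q(\nu_{t+1})\ge c\,\E\Psi_q((Q_1\delta_0)_{t-1})\ge c'A_t.$$
The last step is Minkowski's inequality, applied to the noise on $[0,1]$ only.

In particular $A_{s+t+1}\ge cA_sA_t$. If $A$ is unbounded, then $cA_t>2$ for some $t\ge1$. This forces exponential growth, and it is an open condition on $(q,\beta)$. By \eqref{up}, the set where $A$ is bounded is thus the set where $\E Z_t^q$ is subexponential, and this set is closed. Monotonicity in $\beta$ follows from (F1), and left-continuity from closedness.

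Finally, for an integer $n$,
$$\E Z_t^n=E_0^{\otimes n}\exp\Big\{\beta^2\sum_{i<j}\int_0^tV(W^i_s-W^j_s)\d s\Big\}.$$
Confining the paths to a small ball gives growth rate at least $cn^2-Cn$. So $p<\infty$.
\end{proof}

The next lemma is used throughout the paper.

\begin{lemma}\label{stop}
{\rm(a)} For every stopping time $\tau$, $\E[\Psi_p(\rho_\tau);\tau<\infty]\le C|\rho|^p$.

{\rm(b)} If $q>p$ and $\tau$ is a bounded stopping time, then
$$\Psi_q(\rho)+\E\int_0^\tau\Psi_q(\rho_t)\,\d t\le C\,\E[\Psi_q(\rho_\tau);\tau<\infty].$$
If also $q\ge2$, the same holds for $\tau=\tau_u$ with $u\ge|\rho|$.
\end{lemma}
\begin{proof}
(a) Let $0<\mu\le1$ and $A_t=A_t(p)$. By \eqref{up}, \eqref{low} and the Markov property,
$$|\rho|^p\int_0^\infty\e^{-\mu t}A_t\,\d t\ge\E\int_{\tau+2}^\infty\e^{-\mu t}\Psi_p(\rho_t)\,\d t\ge c\,\E[\e^{-\mu\tau}\Psi_p(\rho_\tau);\tau<\infty]\int_1^\infty\e^{-\mu t}A_t\,\d t .$$
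The two integrals of $A$ are finite, and comparable uniformly in $\mu$. Divide and let $\mu\to0$.

(b) By \eqref{low}, there is $t_0$ such that $\E\Psi_q(\rho_{t_0})\ge2\Psi_q(\rho)$ for all $\rho$. Hence
$$2\,\E\int_0^\tau\Psi_q(\rho_t)\d t\le\E\int_{t_0}^{\tau+t_0}\Psi_q(\rho_t)\d t.$$
Rearranging,
$$\E\int_0^{t_0}\Psi_q(\rho_t)\d t+\E\int_0^\tau\Psi_q(\rho_t)\d t\le\E\int_\tau^{\tau+t_0}\Psi_q(\rho_t)\d t .$$
The first term is at least $\int_0^{t_0}\Psi_q(Q_t\rho)\d t\ge c\Psi_q(\rho)$. The right side is at most $C\E\Psi_q(\rho_\tau)$ by \eqref{up}.

If $q\ge2$, then $\E\int_0^{\tau_u}\Psi_q(\rho_t)\d t\le Cu^{q-2}\E\langle Z^\rho\rangle_{\tau_u}<\infty$. So $\E[\Psi_q(\rho_T);T<\tau_u]\to0$ along a sequence $T\to\infty$, and we may pass to the limit from $\tau_u\wedge T$.
\end{proof}

\begin{lemma}\label{slow}
If $1<q<p$ and $T\ge1$, then $\int_0^TA_t(q)\,\d t\le CT^\eta$, where $\eta=2(d+1)\frac{p-q}{p-1}$.
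\end{lemma}
\begin{proof}
Take $\rho=\delta_0$, and let $\sigma_j$ be the first time that $\Psi_p(\rho_t)\ge2^{jp}\Psi_p(\delta_0)$. Lemma \ref{stop}(a) gives $\P(\sigma_j<\infty)\le C2^{-jp}$. Let $q'=2p-q$. Up to time $\sigma_{j+1}$ we have $\Psi_{q'}\le C2^{j(q'-p)}\Psi_p$, so the two parts of Lemma \ref{stop} give
$$\E\int_0^{\sigma_{j+1}\wedge T}\Psi_{q'}(\rho_t)\d t\le C2^{j(q'-p)}.$$
Since $\|Z_t\|_p\le C(1+t)^d$ by \eqref{up}, H\"older's inequality gives
$$\E\int_{\sigma_j\wedge T}^TZ_t\,\d t\le CT^{d+1}2^{-j(p-1)}.$$
Write $q=\theta q'+1-\theta$, so that $\Psi_q(\rho_t)\le\Psi_{q'}(\rho_t)^\theta Z_t^{1-\theta}$. By H\"older's inequality again,
$$\E\int_{\sigma_j\wedge T}^{\sigma_{j+1}\wedge T}\Psi_q(\rho_t)\d t\le C2^{j(q-p)}T^{(d+1)(1-\theta)}.$$
Sum over $j\ge0$, and note that $1-\theta\le2(p-q)/(p-1)$.
\end{proof}

\begin{prop}\label{decay}
Suppose that $1+2/d<p(\beta)\le2$, and let $\kappa=\frac14\min(1,\gamma(p)-1)$. For all $q<p$ close enough to $p$, the martingale $Z$ is bounded in $L^q$, and for $T\ge1$,
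\begin{gather}
\int_T^\infty A_t(q)\,\d t\le CT^{-\kappa},\qquad\|Z_\infty-Z_T\|_q\le CT^{-\kappa/2},\label{rate}\\
\E\int_0^\infty\Psi_q(\rho_t)\,\d t\le C\int_0^\infty\Psi_q(Q_s\rho)\,\d s.\label{pot}
\end{gather}
Moreover, $p$ is right-continuous at $\beta$.
\end{prop}
\begin{proof}
We repeatedly use that $x^{q-2}y^2\le Cy^q$ when $0\le y\le Cx$. It\^o's formula gives
\begin{equation}\label{ito}
\E Z_t^q-\E Z_s^q\le C\int_s^tA_v\,\d v.
\end{equation}
Apply \eqref{int1} and \eqref{int2} with $G(x)=x^q$ and $g=\phi_z$, and integrate over $z$. Since $|\phi_y\rho|=\phi\star\rho(y)$, the first bound in \eqref{up} yields
\begin{equation}\label{duh}
\partial_{\beta^2}A_t\le C\int_0^tA_sA_{t-s}\,\d s,\qquad
\E\Psi_q(\rho_t)\le\Psi_q(Q_t\rho)+C\int_0^t\Psi_q(Q_s\rho)A_{t-s}\,\d s .
\end{equation}

Let $\gamma=\gamma(q)>1$. Integrate the second inequality in time and use Lemma \ref{slow}. Splitting the integral over $s$ at $\sqrt T$ and using \eqref{psi}, we get
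$$\E\int_0^{2T}\Psi_q(\rho_t)\d t\le CT^\eta\int_0^\infty\Psi_q(Q_s\rho)\d s\le CT^\eta\big(T^{1/2}\Psi_q(\rho)+T^{(1-\gamma)/2}|\rho|^q\big).$$
By Lemma \ref{slow}, some $s\le T$ has $A_s\le CT^{\eta-1}$, and $\E Z_s^q\le CT^\eta$ by \eqref{ito}. Applying the last display to $\rho=(\delta_0)_s$ gives
$$\int_T^{2T}A_t\,\d t\le CT^{2\eta}\big(T^{-1/2}+T^{(1-\gamma)/2}\big).$$
Since $\eta\to0$ as $q\uparrow p$, the first bound in \eqref{rate} follows. Then \eqref{ito} gives boundedness in $L^q$, and \eqref{duh} gives \eqref{pot}.

For $x,y>0$ we have $x^q-y^q-qy^{q-1}(x-y)\ge c(x-y)^2(x+y)^{q-2}$. With H\"older's inequality, this gives $\|Z_\infty-Z_T\|_q^2\le C(\E Z_\infty^q-\E Z_T^q)$, compare \cite{JL4}. This completes \eqref{rate}.

Finally, \eqref{duh} shows that $S_T=\int_0^TA_t\,\d t$ satisfies $\partial_{\beta^2}S_T\le CS_T^2$, with $C$ independent of $T$ and $\beta$. So $S_\infty$ stays finite for $\beta'>\beta$ close to $\beta$, and \eqref{ito} gives $p(\beta')\ge q$. This step is a differential form of the perturbation argument of \cite{J2}.
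\end{proof}

\begin{lemma}\label{two}
We have $p(\beta_2)=2$, and $p(\beta)<2$ for $\beta>\beta_2$.
\end{lemma}
\begin{proof}
Let $\mathcal B_\mu=\beta^2V^{1/2}(\mu-\Delta)^{-1}V^{1/2}$, a compact, positivity preserving operator on $L^2(\R^d)$ for $\mu\ge0$. By the Birman--Schwinger principle, $\E Z_t^2$ is bounded if $\|\mathcal B_0\|<1$ and grows exponentially if $\|\mathcal B_0\|>1$. Thus $\|\mathcal B_0\|=1$ at $\beta_2$. Lemma \ref{basic} gives $p(\beta_2)\ge2$, and $p<2$ beyond $\beta_2$.

Take $\beta=\beta_2$, and let $w=\mathcal B_0w\ge0$ be the normalized top eigenfunction. It satisfies $w\le CV^{1/2}$. We have $A_t(2)=E[V(X_t)\exp(\beta^2\int_0^tV(X_s)\d s)]$, where $X$ starts at $0$ and has generator $\Delta$. Expand the exponential. For $\mu\le1$, the kernel of $(\mu-\Delta)^{-1}$ is bounded below on bounded sets, so
$$\int_0^\infty\e^{-\mu t}A_t(2)\,\d t\ge c\sum_{n\ge0}\langle w,\mathcal B_\mu^nw\rangle\ge c\sum_{n\ge0}\langle w,\mathcal B_\mu w\rangle^n=\frac c{\langle w,(\mathcal B_0-\mathcal B_\mu)w\rangle}.$$
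The denominator is at most $C\int_0^\infty(1-\e^{-\mu t})\min(1,t^{-d/2})\d t$. For small $\mu$, this is $O(\mu^{1/2})$ if $d=3$, and $O(\mu\log(1/\mu))$ if $d\ge4$.

Suppose that $p>2$, and let $q\in(2,p)$. Apply Jensen's inequality under the probability measure $\mu\e^{-\mu t}\,\phi\star(\delta_0)_t(y)\,\d t\,\d y\,\d\P$. Together with Lemma \ref{slow}, it gives
$$\Big(\mu\int_0^\infty\e^{-\mu t}A_t(2)\,\d t\Big)^{q-1}\le\mu\int_0^\infty\e^{-\mu t}A_t(q)\,\d t\le C\mu^{1-\eta}.$$
Let $\mu\to0$ and then $q\uparrow p$. For $d\ge4$ this is a contradiction. For $d=3$ it forces $p\ge3$.

To exclude this, we use the Efimov effect \cite{Yaf,Sob}, in the following form. Consider three particles in $\R^3$ with bounded, nonpositive, compactly supported pair potentials. Suppose that each two-body operator is nonnegative and has a zero-energy resonance. Then the three-body operator, with the center of mass removed, has infinitely many negative eigenvalues.

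Here the two-body operator is $-\Delta-\beta_2^2V\ge0$. It has a resonance because $w=\mathcal B_0w$ and $\int V^{1/2}w>0$. Hence the operator
$$\mathcal H=-\tfrac12\sum_{i=1}^3\Delta_{x_i}-\beta_2^2\sum_{i<j}V(x_i-x_j)$$
satisfies $\langle F,\mathcal HF\rangle<0$ for some smooth, compactly supported $F\ge0$. By the Feynman--Kac formula and Jensen's inequality, $C\,\E Z_t^3\ge\langle F,\e^{-t\mathcal H}F\rangle\ge c\e^{ct}$. Thus $p<3$.
\end{proof}

The last ingredient says that the mass does not become large without localizing. For the lattice polymer started from a point, statements of this kind are in \cite{JL1,JL2}. We need one that is uniform in the initial measure.

\begin{lemma}\label{loc}
For every $\beta>0$ there is $\delta>0$ such that $\varsigma_u=\inf\{t:\m(\rho_t)\ge\delta u\}$ satisfies
$$\P(\varsigma_u\le\tau_u,\ \varsigma_u<\infty)\ge\delta\,\P(\tau_u<\infty)\qquad\text{whenever }u\ge2|\rho|.$$
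Consequently, for all $\rho$ and $u>0$,
\begin{equation}\label{tailup}
\P(\tau_u<\infty)\le C|\rho|^pu^{-p}.
\end{equation}
\end{lemma}
\begin{proof}
By linearity we may take $u=1$. Put $\tau=\tau_1$, $\pi=\P(\tau<\infty)$ and $m=\sup_{t\le\tau}\m(\rho_t)\le C$. It suffices to prove that, with $C$ independent of $\delta\in(0,1)$,
\begin{equation}\label{absorb}
\pi\le C\,\P(m>\delta)+C\delta\pi .
\end{equation}

If $\beta>\beta_2$, then $p<2$. Lemma \ref{stop}(b) with $q=2$ gives
$$\pi/4\le\E\langle Z^\rho\rangle_\tau\le C\E[m;\tau<\infty],$$
and \eqref{absorb} follows.

Let $\beta\le\beta_2$. By Proposition \ref{decay} at $\beta_2$ and (F1), \eqref{pot} holds for some $q\in(1+2/d,2)$. Put $\alpha=q-1-2/d$. For $|\rho|\le1$, the right side of \eqref{pot} is at most
$$C\int_0^\infty\min(\m(\rho),s^{-d/2})^{q-1}\d s\le C\m(\rho)^\alpha.$$
Also $\Psi_2\le C\Psi_q$ before $\tau$. So at any stopping time, the conditional expectation of the remaining increment of $\langle Z^\rho\rangle$ up to $\tau$ is at most that of $Cm^\alpha$. The Garsia--Neveu lemma \cite[Ch.~VI]{DM} turns this into $\|\langle Z^\rho\rangle_\tau\|_n\le Cn\|m^\alpha\|_n$ for $n\ge1$. By the Burkholder--Davis--Gundy (BDG) inequality, $\pi\le C_n\E m^{\alpha n}$.

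On the other hand, apply Lemma \ref{stop}(b), with exponent $p+1$, from the first time that $\m(\rho_t)\ge v$. It gives $\pi\ge cv^{p+1}\P(m>v)$. Choosing $\alpha n\ge p+2$ and integrating over $v<\delta$ proves \eqref{absorb}.

Finally, \eqref{tailup} follows from \eqref{psi} and Lemma \ref{stop}(a) applied to $\varsigma_u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
If $p>1$, then \eqref{tailup} makes $\sup_tZ_t$ integrable, so weak disorder holds.

Conversely, assume weak disorder, and let $\rho=\delta_0$ and $q>p$. Choose $u$ and $c_0>0$ with $\P(\tau_u=\infty,\ \inf_tZ_t\ge2c_0)\ge2c_0$. By Markov's inequality, for $R$ large, $\rho_t$ gives mass more than $c_0$ to $\{|x|>R\sqrt t\}$ with probability at most $c_0$. By H\"older's inequality, $\E[\Psi_q(\rho_t);t<\tau_u]\ge ct^{-\gamma(q)}$ for $t\ge1$. Lemma \ref{stop}(b) says that the left side is integrable in $t$. So $\gamma(q)>1$, and $p\ge1+2/d$.

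Thus $p\ge1+2/d$ for $\beta<\bar\beta$, and $p=1$ for $\beta>\bar\beta$. By left-continuity $p(\bar\beta)\ge1+2/d$, so weak disorder holds at $\bar\beta$. Since $\bar\beta\ge\beta_2$, we have $p(\bar\beta)\le2$. As $p$ is not right-continuous at $\bar\beta$, Proposition \ref{decay} forces $p(\bar\beta)=1+2/d$. By Lemma \ref{two}, $\bar\beta>\beta_2$.

The conditional expectation in (F1) is the Ornstein--Uhlenbeck operator. Nelson's hypercontractive inequality \cite{Nel} therefore bounds the $L^{1+(q-1)/\theta^2}$ norm of $Z_t$ at $\theta\beta$ by its $L^q$ norm at $\beta$. Hence $p(\theta\beta)-1\ge\theta^{-2}(p(\beta)-1)$, and $p$ is strictly decreasing on $(0,\bar\beta]$. Continuity on $[\beta_2,\bar\beta]$ follows from Lemma \ref{basic} and Proposition \ref{decay}.

The convergence of $u_\eps(x)$ is that of $Z_t$. For $u_\eps(f)$ we argue as in \cite{CNN}. Replacing $Z_{\eps^{-2}}(\cdot)$ by $Z_S(\cdot)$ makes an $L^1$ error that is small for large $S$, uniformly in small $\eps$. For fixed $S$, the field $Z_S(\cdot)$ is stationary, has mean one, and its covariance vanishes at infinity.
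\end{proof}

\section{Proof of Theorem \ref{thm2}: a boundary Harnack principle}\label{sec2}

In this section $\beta\le\bar\beta$. We prove the following stronger statement, whose uniformity is needed in Section \ref{sec3}.

\begin{prop}\label{tail}
There is a function $\h$, positive on nonzero finite measures and homogeneous of degree $p$, such that
\begin{equation}\label{hcomp}
cu^p\,\P(\tau_u<\infty)\le\h(\rho)\le Cu^p\,\P(\tau_u<\infty)\qquad(u\ge2|\rho|).
\end{equation}
Moreover, $u^p\,\P(Z^\nu_\infty>u)/\h(\nu)\to p-1$ as $u\to\infty$, uniformly over probability measures $\nu$.
\end{prop}

We compare $\h$ with the translation invariant functions
$$H_u(\rho)=u^{p-1}\E(Z^\rho_\infty-u)_+ ,$$
using the oscillation argument familiar from boundary Harnack principles. Note that $H_u(b\rho)=b^pH_{u/b}(\rho)$, and that $H_u(\rho)\le C|\rho|^p$ by \eqref{tailup}. Since $Z^\rho_\infty\le u$ on $\{\tau_u=\infty\}$, the Markov property gives
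\begin{equation}\label{harm}
H_u(\rho)=\E[H_u(\rho_\tau);\tau<\infty]\qquad\text{for stopping times }\tau\le\tau_u .
\end{equation}
Let $\operatorname{dist}$ be the bounded Lipschitz distance between measures.

\begin{lemma}\label{equi}
For $u\ge1$ we have $H_u(\delta_0)\ge2^{-p}$. There is a nondecreasing function $\omega$ with $\omega(0+)=0$ such that $|H_u(\rho)-H_u(\rho')|\le\omega(\operatorname{dist}(\rho,\rho'))$ for all $u>0$ and $|\rho|,|\rho'|\le2$.
\end{lemma}
\begin{proof}
Let $F(u)$ be the supremum of $\P(\tau_u<\infty)$ over initial probability measures. Then $F(uv)\le F(u)F(v)$ for $u,v\ge1$. If $F(u)<u^{-p}$ for some $u>1$, then $\sup_tZ_t$ has a moment of order larger than $p$, which is impossible. For a probability measure $\nu$, Jensen's inequality gives $H_u(\delta_0)\ge H_u(\nu)\ge u^p\P(\tau_{2u}<\infty)$. The first claim follows.

By convexity,
$$H_u(\rho)-H_u(\rho')\le\int g\,\d(\rho-\rho'),\qquad g(x)=u^{p-1}\E[Z_\infty(x);Z^\rho_\infty>u].$$
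It suffices to bound $g$ and its modulus of continuity, uniformly in $u$ and $\rho$. If $\P(|X|>v)\le K^pv^{-p}$ for all $v$, then $\E[|X|;\mathcal A]\le CK\,\P(\mathcal A)^{1-1/p}$ for every event $\mathcal A$. With \eqref{tailup}, this gives $g\le C$.

Let $\zeta$ be the total variation distance between $(\delta_x)_1$ and $(\delta_{x'})_1$. Applying \eqref{tailup} after time $1$, we get $\P(|Z_\infty(x)-Z_\infty(x')|>v)\le Cv^{-p}\E\zeta^p$. Hence $|g(x)-g(x')|\le C\|\zeta\|_p$. The density of $(\delta_x)_1$ is the heat kernel times a Brownian bridge average of $\Lambda_1$. That average is bounded and continuous in $x$, as an element of $L^p(\P)$. By Minkowski's inequality, $\|\zeta\|_p\to0$ as $x-x'\to0$.
\end{proof}

Next, a localized measure can be steered close to a point mass of prescribed size. Let $\delta$ be as in Lemma \ref{loc}.

\begin{lemma}\label{steer}
For each $\eta\in(0,1)$ there are $L\ge1$, $t_\eta>0$ and $c_\eta>0$ with the following property. If $|\rho|\le1$ and $\m(\rho)\ge\delta$, then $\P(\operatorname{dist}(\rho_{t_\eta}/L,\delta_z)\le\eta)\ge c_\eta$ for some $z\in\R^d$.
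\end{lemma}
\begin{proof}
After a translation, $\rho(\B_{r_0})\ge c$, and we take $z=0$. The function $V$ attains its maximum only at $0$. Choose $r>0$ with $V_r:=\inf_{\B_r}V>\sup_{|x|\ge\eta/4}V(x)$. Since $\E\rho_1(\B_r)\ge c$ and $\E|\rho_1|^2\le C$, there is $c_1>0$ such that the event
$$\{\rho_1(\B_r)\ge c_1,\ |\rho_1|\le1/c_1\}$$
has probability at least $c_1$. On this event, for $L>1/c_1$, define $\lambda$ by $\rho_1(\e^{\lambda V})=L$. Then
$$\log(c_1L)/V(0)\le\lambda\le\log(L/c_1)/V_r .$$
By the choice of $r$, we may fix $L$ so large that $\e^{\lambda V}\rho_1/L$ is within $\eta/2$ of $\delta_0$.

Condition on the noise up to time $1$. On $[1,1+s]$, add the drift $\lambda\phi(y)/(\beta s)$ to the white noise. This multiplies the weight of a path by $\exp(\frac\lambda s\int_1^{1+s}V(W_v)\d v)$. The expected distance between the resulting measure at time $1+s$ and $\e^{\lambda V}\rho_1$ is at most
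$$\frac1{c_1}\sup_x\E E_x\Big[\big|\Lambda_s\e^{\frac\lambda s\int_0^sV(W_v)\d v}-\e^{\lambda V(x)}\big|+\e^{\lambda V(0)}|W_s-x|\Big].$$
This tends to zero with $s$, uniformly in the allowed $\lambda$. Fix $s$ so that the distance is below $\eta/2$ with probability at least $1/2$. By the Cameron--Martin formula and the Cauchy--Schwarz inequality, the same event has probability at least $\frac14\exp(-\lambda^2V(0)/(\beta^2s))$ without the drift. Take $t_\eta=1+s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tail}]
The metric $\operatorname{dist}$ is separable. By Lemma \ref{equi} and a diagonal argument, along some sequence $U\to\infty$ the limit
$$\h(\rho)=\lim\frac1{\log U}\int_1^UH_u(\rho)\,\frac{\d u}u$$
exists for all $\rho$. It is translation invariant and homogeneous of degree $p$. It satisfies $\h(\rho)\le C|\rho|^p$ and both conclusions of Lemma \ref{equi}. By bounded convergence, it satisfies \eqref{harm} for every $u$. In particular, the upper bound in \eqref{hcomp} holds. For $u\le1$, that bound holds for $H_1$ as well.

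Fix $\eta$, let $M=\max(2L,2/c_\eta)$, and let $u\le1/M$. Suppose that $D=c_1\h+c_2H_1$ is nonnegative on measures of mass at most $Mu$. Let $|\rho|\le u/2$. We apply \eqref{harm} to $D$ at the time $(\varsigma_u+t_\eta)\wedge\tau_{Mu}$.

On the event of Lemma \ref{loc}, Lemma \ref{steer} applies to $\rho_{\varsigma_u}/u$. The conditional probability that the mass later reaches $Mu$ is at most $c_\eta/2$, by Doob's inequality. Using Lemma \ref{equi}, we obtain
\begin{equation}\label{key}
D(\rho)\ge\tfrac12\delta c_\eta\,\P(\tau_u<\infty)\,\Big(D(Lu\delta_0)-(|c_1|+|c_2|)(Lu)^p\omega(\eta)\Big)_+ .
\end{equation}

First take $D=\h$ and one small $\eta$. By homogeneity, this gives the lower bound in \eqref{hcomp} for all $u$. Lemma \ref{stop}(b) shows that $\P(\tau_u<\infty)>0$ when $\rho\ne0$. So $\h>0$, and $H_1/\h$ is bounded on $\{0<|\rho|\le1/2\}$.

For $a\le1/2$, let $\overline R(a)$ and $\underline R(a)$ be the supremum and the infimum of $H_1/\h$ over $0<|\rho|\le a$. Let $O(a)=\overline R(a)-\underline R(a)$, a nondecreasing function of $a$. Apply \eqref{key}, with $u=a/M$, to the two functions
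$$\overline R(a)\h-H_1\qquad\text{and}\qquad H_1-\underline R(a)\h .$$
Their values at $Lu\delta_0$ add up to $O(a)(Lu)^p\h(\delta_0)$. Dividing by $\h(\rho)$ and using \eqref{hcomp}, we get
$$O(a)-O\big(a/(2M)\big)\ge c'_\eta\big(O(a)\h(\delta_0)-C\omega(\eta)\big),$$
where $c'_\eta>0$ does not depend on $a$, and $C$ depends on neither $a$ nor $\eta$. Let $a\to0$ and then $\eta\to0$. This shows that $O(0+)=0$.

Thus $H_u(\nu)/\h(\nu)$ converges to a constant as $u\to\infty$, uniformly in $\nu$. The constant is $1$, by the definition of $\h$. In other words,
$$\int_u^\infty\P(Z^\nu_\infty>v)\,\d v\sim\h(\nu)u^{1-p}\qquad\text{uniformly in }\nu.$$
The integrand is monotone, so taking difference quotients completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm3} and Corollary \ref{cor}: Laplace transforms}\label{sec3}

Now $\beta\in[\beta_2,\bar\beta)$. By Theorem \ref{thm1} we have $1+2/d<p\le2$, so Proposition \ref{decay} applies. Put $\psi(a)=a^p$ if $p<2$, and $\psi(a)=a^2\log(\e+1/a)$ if $p=2$. Then $\psi(\lambda a)\sim\lambda^p\psi(a)$ as $a\to0$, and $\psi(\lambda a)\le C\lambda\psi(a)$ for $a\le1$ and bounded $\lambda$. By \eqref{tailup}, for all $T\le\infty$,
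\begin{equation}\label{trunc}
\E(Z^\rho_T\wedge1)^2\le C\psi(|\rho|).
\end{equation}
The starting point is \eqref{int2} with $G(x)=\e^{-x}$ and $g=1$. It gives the exact formula
\begin{equation}\label{laplace}
\log\E\e^{|\rho|-Z^\rho_T}=\frac{\beta^2}2\int_0^T\!\!\int\Gamma_{T-s}(Q_s\rho,y)\,\d y\,\d s,\qquad\Gamma_T(\rho,y)=\frac{\E[(Z_T^{\phi_y\rho})^2\e^{-Z^\rho_T}]}{\E\e^{-Z^\rho_T}} .
\end{equation}

\begin{lemma}\label{dom}
If $\rho$ has a density bounded by $M$, then $\Gamma_T(\rho,y)\le C_M\,\psi(\rho(\B(y,r_0)))$.
\end{lemma}
\begin{proof}
Write $Z_T^\rho=Y+Y'$, where $Y$ comes from the restriction of $\rho$ to $\B(y,r_0)$. Then $(Z_T^{\phi_y\rho})^2\e^{-Y}\le C(Y\wedge1)^2$. By (F3), the numerator of $\Gamma_T$ is at most $C\,\E(Y\wedge1)^2\,\E\e^{-Y'}$, and the denominator is at least $\e^{-\E Y}\E\e^{-Y'}$. Now use \eqref{trunc}.
\end{proof}

The main work is to find the asymptotics of $\Gamma$.

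\begin{prop}\label{local}
There is $k\in(0,\infty)$ with the following property. Let $g\ge0$ be bounded, Lipschitz and integrable, with $g(0)=1$, and let $t\in(0,1]$. If $a,\eps\to0$ with $\psi(a)/\eps^{d+2}$ bounded above and below, then
$$\Gamma_{t/\eps^2}\big(ag(\eps\,\cdot),0\big)\sim k\,\psi(a).$$
\end{prop}

We deduce the theorem first.

\begin{proof}[Proof of Theorem \ref{thm3}, assuming Proposition \ref{local}]
Let $a=\eps^d/b_\eps$. Then $\psi(a)/\eps^{d+2}\to c_*$, where $c_*=1$ if $p<2$ and $c_*=(d+2)/2$ if $p=2$. Let $f\ge0$ be nonzero and Lipschitz, with $f(x)\le C(1+|x|)^{-d-1}$, and let $\rho=af(\eps\,\cdot)$. The variable $Y_\eps(f)=b_\eps^{-1}(u_\eps(f)-\int f)$ has the law of $Z^\rho_{\eps^{-2}}-|\rho|$. Rescaling \eqref{laplace} gives
$$\log\E\e^{-Y_\eps(f)}=\frac{\beta^2}2\int_0^1\!\!\int\eps^{-d-2}\,\Gamma_{(1-s)/\eps^2}\big(a\,Q_sf(y+\eps\,\cdot),0\big)\,\d y\,\d s .$$
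By Lemma \ref{dom}, the integrand is at most $C(1+|y|)^{-d-1}$. Apply Proposition \ref{local} with amplitude $aQ_sf(y)$. It shows that, for $0<s<1$, the integrand tends to $c_*k\,(Q_sf(y))^p$. With $\sigma^p=c_*k\beta^2/2$, we conclude that
$$\E\e^{-Y_\eps(f)}\to\E\e^{-\sigma\mathcal U_p(f)}.$$

For $f\in\mathcal S$, apply this to $\lambda_1f_++\lambda_2f_-$ with $\lambda_1,\lambda_2\ge0$. The variables $Y_\eps(f_\pm)$ are centered with bounded Laplace transforms, hence tight. Their joint Laplace transform converges on the whole quadrant, which identifies the joint limit. So $Y_\eps(f)\to\sigma\mathcal U_p(f)$ in law. Joint convergence for several $f$ follows by linearity.
\end{proof}

The proof of Proposition \ref{local} needs two lemmas. The first will give $k>0$.

\begin{lemma}\label{positive}
For large $r$, $\h(\one_{\B_r})\ge cr^{d+2}$.
\end{lemma}
\begin{proof}
Let $\rho=\one_{\B_r}$ and $v=r^{d+1}$. Take $q$ as in Proposition \ref{decay}, with $(d+1)(p-q)<\kappa/2$. We estimate
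$$N=\int_0^\infty\!\!\int\P\big(\phi\star\rho_t(y)>\|\phi\|_\infty v\big)\,\d y\,\d t$$
in two ways. The event can occur only after $\tau_v$. By the Markov property, \eqref{up}, \eqref{rate} and \eqref{hcomp},
$$N\le Cv^{-q}\,\E\int_{\tau_v}^\infty\Psi_q(\rho_t)\,\d t\le C\,\P(\tau_v<\infty)\le Cv^{-p}\h(\rho).$$

For the lower bound, let $r\le t\le r^2$ and $|y|\le r/2$. By time reversal, $\phi\star\rho_t(y)$ has the law of the final value $M_t$ of the martingale
$$M_s=(\phi_y)_s(Q_{t-s}\one_{\B_r}),\qquad s\le t.$$
The increments of its bracket are dominated by those of $\langle Z^{\phi_y}\rangle$. So BDG and \eqref{rate} give $\|M_t-M_r\|_q\le Cr^{-\kappa/2}$. Next, $M_r\ge c\,(\phi_y)_r(\B_r)$. Also $\E(\phi_y)_r(\B_r^c)\le C\e^{-cr}$ and $\|Z^{\phi_y}_\infty-Z^{\phi_y}_r\|_q\le Cr^{-\kappa/2}$. By Markov's inequality and Proposition \ref{tail},
$$\P(M_t>\|\phi\|_\infty v)\ge\P(Z^\phi_\infty>Cv)-Cv^{-q}r^{-\kappa/2}-C\e^{-cr}\ge cv^{-p}.$$
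Hence $N\ge cr^{d+2}v^{-p}$.
\end{proof}

The second lemma treats a local version of $\Gamma$. For $r\ge r_0$, set
$$K(a,r)=\psi(a)^{-1}\,\E\big[(aZ^\phi_\infty)^2\exp\big(-aZ_\infty^{\one_{\B_r}}\big)\big].$$
It is nonincreasing in $r$, and bounded by \eqref{trunc}.

\begin{lemma}\label{Klim}
There is $k\in(0,\infty)$ such that
$$\lim_{\theta\to0}\ \limsup_{a\to0}\ \sup_{\log(1/a)\le r\le a^{-\theta}}|K(a,r)-k|=0 .$$
\end{lemma}
\begin{proof}
\emph{The case $p=2$.} Let $X=Z^\phi_\infty$ and $k=2\h(\phi)$. Proposition \ref{tail} gives $\E[X^2;X\le v]\sim k\log v$. Since $Z_\infty^{\one_{\B_r}}\ge cX$, we get $K\le k+o(1)$. For the lower bound, take $v=1/(ar^d)\ge a^{d\theta-1}$. By \eqref{tailup}, for $\eta>0$,
$$\E\big[X^2\exp(-aZ_\infty^{\one_{\B_r}})\big]\ge\e^{-\eta}\Big(\E[X^2;X\le v]-v^2\,\P\big(aZ_\infty^{\one_{\B_r}}>\eta\big)\Big)\ge\e^{-\eta}\big(\E[X^2;X\le v]-C\eta^{-2}\big).$$
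Hence $K\ge(1-d\theta)k-o(1)$.

\smallskip
\emph{The case $p<2$. Step 1: an identity.} Let $\rho=\one_{\B_r}$ and $\chi(z)=\e^{-z}-1+z$. Integrate \eqref{int2} over $s\le S$, and let $t\to\infty$. This gives
\begin{equation}\label{flux}
a^{-p}\big(\E\chi(aZ^\rho_\infty)-\E\chi(aZ_\infty^{Q_S\rho})\big)=\frac{\beta^2}2\int_0^S\!\!\int J(s,y)\,\d y\,\d s,
\end{equation}
where, by \eqref{trunc},
$$J(s,y)=a^{2-p}\,\E\big[(Z_\infty^{\phi_yQ_s\rho})^2\exp(-aZ_\infty^{Q_s\rho})\big]\le C\,(\phi\star Q_s\rho(y))^p .$$
We may also take $S=\infty$ and drop the second expectation in \eqref{flux}. Indeed, it tends to zero by \eqref{laplace} and Lemma \ref{dom}, because $\gamma(p)>1$.

Integrate $\chi'$ against the uniform tail asymptotics of Proposition \ref{tail}. For a constant $c_p>0$, every $\eta>0$ and every finite measure $\zeta$, we obtain
\begin{equation}\label{taub}
|\E\chi(Z^\zeta_\infty)-c_p\h(\zeta)|\le\eta\,\h(\zeta)+C_\eta|\zeta|^2 .
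\end{equation}
In particular,
\begin{equation}\label{hJ}
c_p\h(\rho)=\lim_{a\to0}\frac{\beta^2}2\int_0^\infty\!\!\int J(s,y)\,\d y\,\d s .
\end{equation}
The bound on $J$ then gives $\h(\rho)\le Cr^{d+2}$, and in the same way $\h(Q_S\rho)\le Cr^{d+2}$.

\smallskip
\emph{Step 2: convergence.} Let $n=2d/(2-p)$, so that $a^2r^{2d}\le a^p$ for $a\le r^{-n}$. Fix $\eta\in(0,1/2)$. Take $S=\lambda r^2$, where $\lambda=\lambda(\eta)>0$ is small. By \eqref{flux} and \eqref{taub}, there is a number $I(r)$, \emph{independent of $a$}, such that
$$\frac1{S|\B_r|}\int_0^S\!\!\int J(s,y)\,\d y\,\d s=I(r)+o(1)$$
as $r\to\infty$, uniformly in $a\le r^{-n}$.

Call $y$ interior if $|y|\le(1-2\lambda^{1/4})r$. If $\lambda$ is small and $r$ is large, then for interior $y$ and $s\le S$,
$$1-\eta\le Q_s\rho\le1\quad\text{on }\B(y,\sqrt r),\qquad Q_s\rho\big(\B(y,r^2)^c\big)\le\e^{-r}.$$
The other $y$ contribute at most $C\eta$ to the average of $J$, because $J\le C\phi\star Q_s\rho$. For interior $y$,
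$$K(a,r^2)-C\eta-o(1)\le J(s,y)\le K((1-\eta)a,\sqrt r)+C\eta .$$
In the lower bound we discarded the mass outside $\B(y,r^2)$. By \eqref{tailup}, it adds more than $\eta$ to the exponent with probability at most $C(a\e^{-r}/\eta)^p=o(a^p)$.

Averaging, we see that $I(r)$ lies between the two bounds, up to $C\eta+o(1)$. Since $I(r)$ does not depend on $a$, we conclude that for large $r$,
\begin{equation}\label{sandwich}
K(a,r^2)\le K(a',\sqrt r)+C\eta\qquad\text{for all }a,a'\le r^{-n}/2 .
\end{equation}
Let $\underline k(r)$ and $\overline k(r)$ be the lower and upper limits of $K(a,r)$ as $a\to0$. Both are nonincreasing, and by \eqref{sandwich} they have a common limit $k$. Sending either $a$ or $a'$ to zero in \eqref{sandwich} shows that $K(a,r)\to k$ as $r\to\infty$, uniformly in $a\le r^{-2n}/2$.

\smallskip
\emph{Step 3: positivity.} In \eqref{hJ}, substitute $(s,y)=(r^2s',ry')$. Then $J\le C(Q_{s'}\one_{\B_2}(y'))^p$, which is integrable because $\gamma(p)>1$. Fix $s'>0$ and $y'$, and let $\ell=Q_{s'}\one_{\B_1}(y')$. For large $r$ we have $\ell/2\le Q_s\rho\le2\ell$ on $\B(y,\sqrt r)$. Therefore $\limsup_{a\to0}J\le C\ell^p\,\overline k(\sqrt r)$. Fatou's lemma, used first in $a$ and then in $r$, gives
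$$\limsup_{r\to\infty}r^{-d-2}\h(\one_{\B_r})\le Ck.$$
By Lemma \ref{positive}, $k>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Let $\rho=ag(\eps\,\cdot)$ and $T=t/\eps^2$. Fix a small $\theta>0$, and put
$$S=a^{-\theta},\qquad r_1=S^{\kappa/(4d)},\qquad r_2=2S^2 .$$
We take $q<p$ close to $p$, depending on $\theta$. Let $X=Z_T^{\phi\rho}$. Split $Z^\rho_T=Y_1+Y_2+Y_3$ according to whether the starting point lies in $\B_{r_1}$, in $\B_{r_2}\setminus\B_{r_1}$, or outside $\B_{r_2}$. With $\bar Y_3=Y_3-\E Y_3$ and $G=X^2\e^{-Y_1}$,
$$\Gamma_T(\rho,0)=\frac{\E[G\,\e^{-Y_2-\bar Y_3}]}{\E[\e^{-Y_1-Y_2-\bar Y_3}]} .$$
By \eqref{laplace} and Lemma \ref{dom}, $\e^{-\bar Y_3}$ is bounded in every $L^j$. Its mean is at least $1$. Since $\E(Y_1+Y_2)\le Car_2^d\to0$, (F3) shows that the denominator is $(1+o(1))\E\e^{-\bar Y_3}$.

We now decouple the numerator. Let $\mathcal G$ be generated by the noise in $[0,S]\times\B_{S^2}$. Let $X'$ and $Y_1'$ be the conditional expectations of $X$ and $Y_1$ given $\mathcal G$, and let $G'=(X')^2\e^{-Y_1'}$. Let $Y_3'$ be the conditional expectation of $\bar Y_3$ given the noise outside this region. A Brownian path travels a distance $S^2/2$ by time $S$ with probability at most $C\e^{-cS^3}$, while $\|\Lambda_S\|_q\le\e^{CS}$. Together with \eqref{rate}, this gives
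$$\|\Delta\|_q\le Car_1^dS^{-\kappa/2},\qquad\E|\bar Y_3-Y_3'|\le C\e^{-cS^3},$$
where $\Delta=|X-X'|+|Y_1-Y_1'|$.

On the cone $\{0\le x\le Cy\}$, the function $x^2\e^{-y}$ is bounded and its gradient is $O(x\wedge1)$. Since $\|X\|_q\le Ca$,
\begin{equation}\label{lip}
\E|G-G'|\le C\,\E[\Delta(X+X')^{q-1}]\le Ca^{q-1}\|\Delta\|_q\le Ca^{q+\theta\kappa/4}\le Ca^{p+\theta\kappa/8}.
\end{equation}
The variable $\e^{-Y_3'}$ is also bounded in every $L^j$, by Jensen's inequality. By H\"older's inequality, replacing $(G,\bar Y_3)$ with $(G',Y_3')$ therefore changes the numerator by $o(\psi(a))$. Likewise, $\E\e^{-Y_3'}=\E\e^{-\bar Y_3}+o(1)$.

Now $G'$ is $\mathcal G$-measurable and $Y_3'$ is independent of $\mathcal G$. Applying (F3) conditionally on $\mathcal G$ for the lower bound, we get
$$\E[G'\e^{-Y_2}]\,\E\e^{-Y_3'}\le\E[G'\e^{-Y_2-Y_3'}]\le\E[G']\,\E\e^{-Y_3'}.$$
Using \eqref{lip} once more, we conclude that
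$$\E[X^2\e^{-Y_1-Y_2}]-o(\psi(a))\le\Gamma_T(\rho,0)\le\E[X^2\e^{-Y_1}]+o(\psi(a)).$$

Finally, in these two expectations we replace $T$ by $\infty$, and $\rho$ by the constant $a$ on $\B_{r_2}$. By \eqref{rate}, the variables change in $L^q$ by at most $Car_2^d(\eps^\kappa+\eps r_2)$. For small $\theta$ this is $O(a^{1+c})$, with $c>0$ independent of $q$. As in \eqref{lip}, the expectations change by $o(\psi(a))$. Thus
$$K(a,r_2)-o(1)\le\Gamma_T(\rho,0)/\psi(a)\le K(a,r_1)+o(1).$$
Let $a\to0$ and then $\theta\to0$, and apply Lemma \ref{Klim}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Convergence to zero is part of Theorem \ref{thm1}. By (F1), $\E|u_\eps(f)-\int f|$ is nondecreasing in $\beta$. For $\beta\in(\beta_2,\bar\beta)$ and small $\eps$, it is at least $c\,\eps^{d-(d+2)/p(\beta)}$, by Theorem \ref{thm3} and Fatou's lemma. This exponent tends to zero as $\beta\uparrow\bar\beta$, because $p(\beta)\to1+2/d$.
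\end{proof}

\end{document}
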